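\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\U{\mathbb{U}}
\def\Y{\mathbb{Y}}
\def\OO{\mathcal{O}}
\def\CC{\mathcal{C}}
\def\FF{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\VV{\mathcal{V}}
\def\fa{\mathfrak{a}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\vol}{vol}

\title{Statistics of $3$-torsion in class groups of cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

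\begin{abstract}
We determine the average size of the $3$-torsion subgroup of the class group of a cubic field, when the fields are ordered by discriminant. It is the average genus number plus an explicit Euler product, and equals approximately $1.271$ for totally real fields and $1.656$ for complex fields. We also find the average among fields with a given genus number and given ramification. The results are unconditional.
\end{abstract}

\section{Introduction}

The heuristics of Cohen, Lenstra and Martinet predict the average size of the $p$-torsion in the class groups of number fields of a fixed degree, provided that $p$ is a good prime. Davenport and Heilbronn~\cite{DH} proved the prediction for $3$-torsion in quadratic fields, and Bhargava~\cite{Bh} proved it for $2$-torsion in cubic fields. Lemke Oliver, Wang and Wood~\cite{LOWW} later treated $3$-torsion in $2$-extensions.

For a cubic field $K$ the prime $3$ is bad. Part of $\Cl_K[3]$ comes from unramified extensions obtained by composing $K$ with abelian fields, and the size of this part is the genus number $g_K$. McGown and Tucker~\cite{MT} determined the distribution of $g_K$, and found its average to be
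\[
\overline g=\frac{119}{117}\prod_{p\equiv1\ (\mathrm{mod}\ 3)}\left(1+\frac{2}{p^2+p+1}\right)\approx1.0785\,.
\]
The rest of $\Cl_K[3]$ is not determined by local data, and to our knowledge the average of $|\Cl_K[3]|$ has not been shown even to be finite. Ellenberg and Venkatesh~\cite{EV} proved that $|\Cl_K[3]|\ll|\Delta|^{1/3+\eps}$, where $\Delta$ is the discriminant, and the known bounds on average, such as those of Frei and Widmer~\cite{FW}, also grow like a power of $|\Delta|$.

Let $u_K$ be the unit rank of $K$, and let $t_K$ be the number of primes that are totally ramified in $K$. Fields are counted up to isomorphism. In Section~\ref{ave} we prove the following.

\begin{theorem}\label{T:1}
Put $u^+=2$ and $u^-=1$. As $K$ runs over cubic fields,
\[
\lim_{X\to\infty}\frac{\displaystyle\sum_{0<\pm\Delta\le X}|\Cl_K[3]|}{\displaystyle\sum_{0<\pm\Delta\le X}1}
=\overline g+\frac1{3^{u^\pm}}\prod_p\left(1+\frac2{p^2+p+1}\right).
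\]
\end{theorem}

This is a consequence of a more precise statement, which shows how the class group depends on the ramification.

\begin{theorem}\label{T:2}
Let $\FF$ be the set of cubic fields with a given sign of discriminant and given completions at finitely many primes. One may also prescribe $g_K$ or $t_K$, or both. Then
\[
\sum_{\substack{K\in\FF\\|\Delta|\le X}}|\Cl_K[3]|=\sum_{\substack{K\in\FF\\|\Delta|\le X}}\left(g_K+3^{\,t_K-u_K}\right)+o(X)\,.
\]
\end{theorem}

Thus every totally ramified prime enlarges the class group on average, whether or not it contributes to the genus number. Some of the resulting averages are as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
 & all fields & $g_K=1$ & $t_K=0$\\
\hline
totally real & $\approx1.271$ & $\approx1.179$ & $10/9$\\
complex & $\approx1.656$ & $\approx1.537$ & $4/3$\\
\hline
\end{tabular}
\end{center}

The last column can be checked against the Cohen--Lenstra heuristics. Write $h_3(d)=|\Cl_{\Q(\sqrt d)}[3]|$. If $t_K=0$ then $|\Cl_K[3]|=h_3(\Delta)/3$, by work of Callahan~\cite{Ca} and Gerth~\cite{Ge}. So this column amounts to the mean values $22/9$ and $6$ for $h_3(d)^2$, which are the predicted ones. Heath-Brown and Pierce~\cite{HBP} had bounded $\sum_{|d|\le X}h_3(d)^2$ by $O(X^{23/18+\eps})$.

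In Section~\ref{NE} we deduce the following.

\begin{corollary}\label{C:1}
At least $87\%$ of totally real cubic fields, and at least $71\%$ of complex cubic fields, have class number prime to $3$. At least $62\%$ of totally real cubic fields have class number prime to $6$.
\end{corollary}

The proof has three parts. First, we express $|\Cl_K[3]|$ through a Selmer group, and we parametrize this group by orbits of $\mathrm{PGL}_3$ on isotropic planes in $\mathfrak{sl}_3$. Second, we write the number of orbits as a period over $\mathrm{PGL}_3$ inside an eight-variable spin group. Each lattice that occurs contains only boundedly many relevant planes on average, so the usual lattice point asymptotics are not available. We use instead the equidistribution theorem of Gorodnik and Oh~\cite{GO}. Third, we show that the nontrivial Selmer elements do not escape into the cusp. This is done in Section~\ref{pairs} by counting quadratic points on a cubic surface. The identity of the Selmer group gives the term $3^{t_K-u_K}$, and the other elements give the genus number.

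Several ingredients come from earlier work. Our planes are representations of the Clifford algebra of a binary cubic form, studied by Haile~\cite{Ha}, and their generic stabilizer appears in the classification of Rizzoli~\cite{Ri}. The product $\circ$ of Section~\ref{planes} is Okubo's; see~\cite[\S34]{KMRT}. The passage from orbits to local masses follows Bhargava and Shankar~\cite{BS}, and cubic forms with a marked value were used in~\cite{BHS}. The sieve in Lemma~\ref{L:sum} follows Erd\H os~\cite{Er} and Shiu~\cite{Sh}.

\section{Preliminaries}

Throughout, $\zeta$ is a primitive cube root of unity, $\omega(n)$ is the number of primes dividing $n$, and $p$-adic valuations satisfy $\ord p=1$. A cubic field is \emph{generic} if neither $\Delta$ nor $-3\Delta$ is a square. We use the correspondence between binary cubic forms and cubic rings, together with the following standard facts.

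\begin{itemize}
\item[(F1)] Cubic fields with given local conditions have a density. Conditions at different primes are independent, and $p$ is totally ramified with probability $1/(p^2+p+1)$. There are $O(X/p^2)$ classes of irreducible integral forms whose discriminant is divisible by $p^2$ and at most $X$ in absolute value~\cite{DH,BST}.
\item[(F2)] An \'etale cubic $\Q_p$-algebra has $\ll(i+1)^{O(1)}p^{\lfloor i/3\rfloor}$ orders of index $p^i$. This follows from the generating function in~\cite{DW}.
\item[(F3)] By class field theory, there are $\ll9^{\omega(n)}h_3(d)$ cubic algebras with resolvent $\Q(\sqrt d)$ and no totally ramified prime outside $n$. By Scholz's reflection theorem, $h_3(-3d)\asymp h_3(d)$.
\end{itemize}

Let $k$ be $\Q$ or $\Q(\zeta)$, and let $f$ be a binary cubic form over $k$ with nonzero discriminant. Write $f=\ell_1^3-\ell_2^3$ with complex linear forms $\ell_i$, and put
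\[
\|v\|_f=\max(|\ell_1(v)|,|\ell_2(v)|)\,,\qquad z(f)=\min_{0\ne v\in\OO_k^2}\frac{\|v\|_f^2}{|\ell_1\wedge\ell_2|}\,.
\]
Then $z(f)\ll1$, and $z(f)$ is comparable to the ratio of the two successive minima. For a cubic extension $E/k$, let $z(E)$ be the value of $z$ at the form attached to $\OO_E$. The shapes of cubic fields are equidistributed (a theorem of Terr; see~\cite{BH}), so the proportion of $K$ with $z(K)<\eps$ tends to $0$ with $\eps$.

We call a family of forms \emph{nearly maximal} if, outside a fixed finite set of primes, they are integral with $\ord\disc\le1$, while at the remaining primes their denominators and $\ord\disc$ are bounded. A bounded multiple of such a form $f$ defines an order of bounded index in its algebra $E$. Hence $z(f)\asymp z(E)$.

For an \'etale cubic algebra $K$ over a field $k$ of characteristic $0$, let $T=\mathrm{Res}_{K/k}\mathbb G_m/\mathbb G_m$, and let $T^1$ be the norm one torus. The isogeny
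\[
\pi:T\to T^1\,,\qquad\beta\mapsto\beta^3/N\beta\,,
\]
has kernel $S$ of order $3$, generated by $(1,\zeta,\zeta^2)$. Galois acts on $S$ through the character of $k(\sqrt{-3\Delta})$. We regard $T^1(k)/\pi T(k)$ as a subgroup of $H^1(k,S)$. For a cubic field $K$, let $U_p\subset T^1(\Q_p)/\pi T(\Q_p)$ be the image of the units of norm one. Let $\Sigma_K$ be the group of classes in $T^1(\Q)/\pi T(\Q)$ that lie in $U_p$ for every $p$. Finally, set
\[
m_K=\frac1{|S(\R)|}\prod_p\frac{|U_p|}{|S(\Q_p)|}\,.
\]

\begin{lemma}\label{L:Selmer}
If $K$ is generic, then
\[
|\Cl_K[3]|=3^{t_K-u_K}|\Sigma_K|\,,\qquad 3m_K=3^{u_K-t_K}g_K\,.
\]
For every $K$ we have $|\Cl_K[3]|\le3^{t_K}|\Sigma_K|$. If $p\ge5$ is not totally ramified, then $U_p$ is the group of unramified classes in $H^1(\Q_p,S)$.
\end{lemma}

\begin{proof}
The classes $\theta\in K^\times/K^{\times3}$ that generate the cube of an ideal form a group of order $3^{u_K}|\Cl_K[3]|$. The map $\theta\mapsto\theta/(N\theta)^{1/3}$ sends this group to $\Sigma_K$. It is onto, because an element of $\Sigma_K$ generates the cube of an ideal after multiplication by a rational number. The kernel consists of the rational classes, so it is generated by the totally ramified primes. These are independent unless $K$ is a pure cubic field. This gives the statements about $\Cl_K[3]$.

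Let $\OO_p=\OO_K\otimes\Z_p$ and $g_p=[\Z_p^\times:N\OO_p^\times]$. A Dirichlet character becomes unramified over $K$ at $p$ exactly when its $p$-component kills $N\OO_p^\times$. Hence $g_K=\prod g_p$ if $K$ is not cyclic.

For a homomorphism write $q=|\mathrm{coker}|/|\ker|$, and let $\OO_p^1$ be the group of units of norm one. The composite
\[
\OO_p^\times/\Z_p^\times\xrightarrow{\ \pi\ }\OO_p^1\longrightarrow\OO_p^\times/\Z_p^\times
\]
is cubing, and has $q=|3|_p^{-2}$. The second map has kernel $\mu_3(\Q_p)$ and cokernel $N\OO_p^\times/\Z_p^{\times3}$, so it has $q=|3|_p^{-1}/g_p$. The first therefore has $q=|3|_p^{-1}g_p$. The index $e_p$ of $\OO_p^\times/\Z_p^\times$ in $\pi^{-1}(\OO_p^1)$ is $3$ if $p$ is totally ramified, and $1$ otherwise. Thus
\[
|U_p|/|S(\Q_p)|=|3|_p^{-1}g_p/e_p\,.
\]
As $|S(\R)|=3^{2-u_K}$, the formula for $m_K$ follows.

If $p\ge5$ is not totally ramified, then over $\Q_p^{\mathrm{ur}}$ every unit of norm one is the cube of a unit of norm one. So $U_p$ consists of unramified classes, and both groups have order $|S(\Q_p)|$.
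\end{proof}

Give $V=\mathfrak{sl}_3$ the quadratic form $\tr A^2$, and put $G=\mathrm{Spin}(V)$. The conjugation action of $H=\mathrm{PGL}_3$ lifts to an embedding $H\subset G$, since the center of $\mathrm{SL}_3$ has odd order. It is a maximal connected subgroup. Indeed, $\mathfrak{so}(V)/\mathfrak{sl}_3$ is the sum of two non-isomorphic irreducible modules dual to each other, while an intermediate Lie algebra acts irreducibly on $V$ and so is reductive, hence self-dual.

Write $[G]=G(\Q)\backslash G(\A)$, and similarly $[H]$. We use Tamagawa measures, so that $\vol[G]=1$ and $\vol[H]=3$; see~\cite{We}. Our main external tool is the following.

\begin{theorem}[Gorodnik--Oh]\label{T:GO}
Let $g_i\in G(\A)$, and suppose that the cubic forms $\det\circ\,g_i$ on $V(\A)$ leave every compact set. Then for every $F\in C_c([G])$,
\[
\int_{[H]}F(hg_i)\,dh\longrightarrow3\int_{[G]}F\,.
\]
\end{theorem}

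This is a special case of~\cite[Theorem 1.7]{GO}. That theorem applies to the translates of $\mathrm{SL}_3(\Q)\backslash\mathrm{SL}_3(\A)$ by $h_ig_i$, for any $h_i\in H(\A)$. Since $H$ has finite centralizer, it shows that no mass escapes. Since $H$ is maximal, it shows that a weak limit is Haar measure unless $\delta_ih_i'g_i$ converges along a subsequence, for some $h'_i\in H(\A)$ and some $\delta_i\in G(\Q)$ normalizing $H$. Such $\delta_i$ preserve $\det$ up to sign, so our hypothesis excludes this. The convergence is therefore uniform in $h_i$, and the measure on $[H]$ is an average of such translates.

\section{Counting pairs of cubic fields}\label{pairs}

Fix a multiple $N$ of $6$. In this section implied constants may depend on $N$. A \emph{pair} $(K,K')$ consists of generic cubic fields with resolvents $\Q(\sqrt\Delta)$ and $\Q(\sqrt{-3\Delta})$, neither of which is totally ramified at a prime outside $N$. Their discriminants have comparable size.

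Let $r$ be a square root of the squarefree part of $-3\Delta$, and let $L=\Q(\zeta,r)$. By Cardano's formula, $K=\Q(\tau+1/\tau)$ and $K'=\Q(\tau'+1/\tau')$, where $\tau^3\in\Q(r)$ and $\tau'^3\in\Q(\sqrt\Delta)$ have norm one. The extension $L(\tau,\tau')/L$ has degree $9$. Define
\[
E=E(K,K')=\Q\bigl(\zeta,\ \tau\tau'+1/(\tau\tau')\bigr)\,.
\]
This cubic extension of $\Q(\zeta)$ is determined by the pair up to complex conjugation.

\begin{proposition}\label{P:pairs}
There is an $\eta_0>0$ such that, for every $\eps>0$, the number of pairs with $|\Delta|\le X$ and $\min(z(K),z(K'),z(E))\le\eps$ is $O(\eps X+X^{1-\eta_0})$. In particular, there are $O(X)$ pairs with $|\Delta|\le X$.
\end{proposition}

By symmetry and dyadic subdivision, we may assume that $z(K)\le z(K')$ and $|\Delta|\asymp X$. Put $B=X^{1/4}$, so that $|r|\asymp B^2$.

The field $L(\tau,\tau')$ has two commuting involutions. The first, written with a bar, fixes $\zeta$ and sends $r,\tau,\tau'$ to $-r,1/\tau,1/\tau'$. The second, written $*$, fixes $r,\tau$ and inverts $\zeta,\tau'$. Put $\|\alpha\|=\max(|\alpha|,|\bar\alpha|)$. With $\overline\Z$ the ring of algebraic integers, define
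\[
\fa_3=6\,(\tau\Q(r)\cap\overline\Z)\,,\qquad
\fa_1=6\,(\tau\tau'L\cap\overline\Z)\,,\qquad
\fa_0=\tau'^{-1}\Q(\sqrt\Delta)\cap\overline\Z\,.
\]
These have rank two over $\Z$, $\Z[\zeta]$ and $\Z$ respectively. On each of them the form $(\alpha^3-\bar\alpha^3)/r$ is nearly maximal (after division by $\sqrt{-3}$ in the last case), with algebra $K$, $E$ and $K'$ respectively. For a basis $\alpha,\alpha'$, the number $(\alpha\bar\alpha'-\bar\alpha\alpha')/r$ lies in a fixed finite set. So the least nonzero values of $\|\alpha\|^2$ are comparable to $B^2z(K)$, $B^2z(E)$ and $B^2z(K')$.

Choose primitive vectors $\alpha_1\in\fa_1$ and $\alpha_3\in\fa_3$. Put $\alpha_2=\alpha_1^*$ and $a_i=\alpha_i\bar\alpha_i$. At a prime above $p\nmid N$, valuations of these numbers lie in $\frac12\Z$, and in $\Z$ if $p\nmid r^2$. Primitivity gives
\begin{equation}\label{E:prim}
\min(\ord\alpha_i,\ord\bar\alpha_i)\le\tfrac12\quad(p\nmid N)\,,\qquad\min(\ord\alpha_i,\ord\bar\alpha_i)\le2\quad(p\mid N)\,.
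\end{equation}
Let $\U\cong\Z^3$ be the set of triples $(n_1,n_2,n_3)$ with $n_1\in\Z[\zeta]$, $n_2=n_1^*$ and $n_3\in\Z$. Let $\Y=\Z\times\U$. For $y=(y_0,\dots,y_3)$ and $u=(u_1,u_2,u_3)$, put
\[
\Phi(y)=y_0^3-y_1y_2y_3\,,\qquad U(u)=(u_1u_2u_3,\,u_1^3,\,u_2^3,\,u_3^3)\,.
\]
The point $P=U(\alpha_1,\alpha_2,\alpha_3)$ lies on the cubic surface $\Phi=0$. Write
\[
P=x+sy\,,\qquad s=cr\,,
\]
with $x,y\in\Y$, $y$ primitive, and $c$ a positive integer. We have $y_1y_2y_3\ne0$, since $\alpha_i/\bar\alpha_i\notin L$. For $\{i,j,k\}=\{1,2,3\}$ define
\[
u_i=\frac{\alpha_i^2\bar\alpha_j\bar\alpha_k-\bar\alpha_i^2\alpha_j\alpha_k}{2s}\,.
\]
Expanding gives
\begin{equation}\label{E:minors}
x_0y_i-x_iy_0=a_iu_i\,,\qquad\alpha_k(x_jy_i-x_iy_j)=\alpha_j^2\bar\alpha_iu_i-\alpha_i^2\bar\alpha_ju_j\,.
\end{equation}
With $t=\nabla\Phi(y)\cdot x$ we also have
\begin{equation}\label{E:third}
\Phi(x+\sigma y)=(\sigma^2-s^2)(\Phi(y)\sigma+t)\,,\qquad U(u)=ty-\Phi(y)x\,.
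\end{equation}
The first identity holds because $\sigma=\pm s$ are roots. For the second, consider
\[
(\nabla\Phi(P)\cdot\bar P)\bar P-(\nabla\Phi(\bar P)\cdot P)P\,,
\]
the third point in which the line $P\bar P$ meets the surface. In terms of the $\alpha_i$ it equals $8s^3U(u)$, and by the first identity it equals $8s^3(ty-\Phi(y)x)$.

It follows that $u\in\U$. Moreover $u\ne0$. Otherwise $P$ would be proportional to $y$, and the element $\alpha_3\bar\alpha_1/(\bar\alpha_3\alpha_1)$ of $\tau'^{-2}L$ would be a cube root of unity. If $\Phi(y)\ne0$, then (\ref{E:third}) gives
\begin{equation}\label{E:recover}
t=\frac{\nabla\Phi(y)\cdot U(u)}{2\Phi(y)}\,,\qquad x=\frac{ty-U(u)}{\Phi(y)}\,,\qquad s^2=-\frac{\nabla\Phi(x)\cdot y}{\Phi(y)}\,.
\end{equation}
In this case $(y,u)$ determines $\{P,\bar P\}$, and hence the pair of fields.

To count the vectors $u$ for a given $y$, we use the linear map
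\[
\beta:\U\to\fa_0\,,\qquad\beta(n)=\sum n_i\beta_i\,,\qquad(\beta_1,\beta_2,\beta_3)=(\alpha_2\bar\alpha_3,\ \alpha_3\bar\alpha_1,\ \alpha_1\bar\alpha_2)\,.
\]
It satisfies
\begin{equation}\label{E:beta}
\beta(n)\overline{\beta(n')}-\overline{\beta(n)}\beta(n')=-2s\det(n,n',u)\,.
\end{equation}
So its kernel is $\U\cap\Q u$. The index of its image is $c$ times the content of $u$, up to bounded factors at the primes dividing $N$.

\begin{lemma}\label{L:cover}
Let $v$ be a place of $\Q$. Suppose that $y\in\Y\otimes\Q_v$ has $\|y\|\asymp1$ and $0<\delta=|\Phi(y)|\ll\eta\le1$. The points of the projective plane of $\U\otimes\Q_v$ satisfying $\|U(u)\wedge y\|\ll\eta\|u\|^3$ can be covered by
\[
\ll\min(\delta^{-1/2},\eta^{-1})\,(1+\log(1/\eta))
\]
balls of radius $\eta$, and by $O(1)$ balls if $|y_0|\asymp1$. For $v=p$ the logarithm is to base $p$. The constants are absolute if $p\ge5$ and the constants in the hypotheses equal $1$.
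\end{lemma}

\begin{proof}
We may assume that $\eta$ is small; in the last case $\eta<1$ suffices. Then $|y_i|\asymp1$ for some $i\ge1$, and $|u_i|\asymp\|u\|$. In the affine coordinates $s_1=u_j/u_i$, $s_2=u_k/u_i$ the conditions read
\[
s_1^3=b_1+O(\eta)\,,\qquad s_2^3=b_2+O(\eta)\,,\qquad s_1s_2=b_0+O(\eta)\,,
\]
where $(b_0,b_1,b_2)=(y_0,y_j,y_k)/y_i$. Put $\sigma^3=\max(|b_1|,|b_2|)$. If $\sigma\asymp1$, as happens when $|y_0|\asymp1$, then $O(1)$ balls suffice. Otherwise $s_1,s_2$ either lie in $\Q_v$ or are conjugate elements of the field $\Q_v(\zeta)$. The conditions are stable under perturbations of size $\eta$, so it is enough to bound the measure of the set and divide by $\eta^2$.

If $\sigma^3\ll\eta$, a solution forces $|b_0|\ll\eta^{2/3}$, so that $\delta\ll\eta^2$. The last condition then bounds the measure by $O(\eta(1+\log(1/\eta)))$. In the other case $\max|s_l|\asymp\sigma$, and a solution forces $\delta\ll\sigma^6$. The larger coordinate lies in at most three discs of radius $O(\eta/\sigma^2)$, and the gradient of $s_1s_2$ has size $\sigma$ there. So the measure is $O(\eta^2/\sigma^3)$.
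\end{proof}

Now fix $Z_1=Z_2$ and $Z_3$, and suppose that $\|\alpha_i\|\asymp A_i=BZ_i^{1/2}$. Put $A=A_1A_2A_3$ and $Z=Z_1Z_2Z_3$. For $y\in\Y$ define
\[
Y=\max\bigl(|y_0|,\ |y_1|A/A_1^3,\ |y_3|A/A_3^3\bigr)\,,\qquad Q=BZ^{1/2}/Y\,.
\]
Since $2sy=P-\bar P$, we have $1\le c\ll Q$.

For $p\nmid N$, let $\rho_p(y)$ be the number of points $[u]$ of the projective plane of $\U/p\U$ with $U(u)\wedge y\equiv0\pmod p$. Then $\rho_p(y)\le3$, and the sum of $\rho_p(y)$ over nonzero $y$ modulo $p$ is $p^3-1$. For primitive $y$ with $\Phi(y)\ne0$, put
\[
w(y)=\left(\frac{Y^3}{|\Phi(y)|}\right)^{4/5}\prod_{p^k\|\Phi(y)}w_p(y)\,,\qquad
w_p(y)=\begin{cases}\rho_p(y)+p^{-1/4}&\text{if $k=1$ and $p\nmid N$,}\\ C\,p^{4k/5-1}\gcd(p,y_0)&\text{otherwise,}\end{cases}
\]
where $C$ is a large constant.

\begin{lemma}\label{L:fibre}
If $\Phi(y)\ne0$, the number of pairs with $z(K')\gg z_0$ that give rise to $y$ is
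\[
\ll w(y)\,Q^{15/4}\left(1+(Zz_0)^{-1/2}+Z^{-1}\right).
\]
\end{lemma}

\begin{proof}
At the infinite place we rescale. We divide $\alpha_i$, $y_0$, $y_i$, $u_i$, $s$ by $A_i$, $Y$, $YA_i^3/A$, $YA_i$, $A/Y$ respectively, and we rescale $x$ in the same way as $P$. All our identities are preserved. Afterwards $\|\alpha_i\|\asymp\|y\|=1$ and $|s|\asymp c/Q$.

At any place write $\delta=|\Phi(y)|$. By (\ref{E:prim}) and (\ref{E:minors}) we have $\|x\wedge y\|\ll\|u\|$. For $p\nmid N$ the constant is $1$, because both sides are integral powers of $p$. Hence (\ref{E:third}) and (\ref{E:recover}) give
\begin{equation}\label{E:local}
\|U(u)\wedge y\|\ll\delta\|u\|\,,\qquad\max(\|P\|,\|\bar P\|)\ll\|u\|^3\delta^{-5/2}\,,
\end{equation}
again with constants $1$ for $p\nmid N$. In particular $\delta\ll\|u\|\ll1$.

We sort the vectors $u$ into classes. At each place we record $\|u\|$, dyadically at infinity. We also record a ball of radius $\eta=\min(1,\delta/\|u\|^2)$ containing $[u]$, taken from Lemma~\ref{L:cover}. To these data we attach the weight
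\[
W_v=\|u\|\eta/\delta=\min(\|u\|/\delta,\ 1/\|u\|)\,.
\]
For a given $\|u\|$, the weights of the balls add up to $\ll\delta^{-3/4}(1+|\log\delta|)$. They add up to $\ll\delta^{-1/2}$ if $v=p\nmid Ny_0$.

Two cases need more care. Let $p\nmid N$, $\delta=p^{-k}$ and $\|u\|=p^{-j}$. By (\ref{E:prim}) and (\ref{E:local}) we have $j\le k$.

Suppose $k=1$. There are $\rho_p(y)$ classes with $j=0$, each of weight $1$, and one class with $j=1$. In the latter, (\ref{E:local}) shows that all the $\alpha_i$ and $\bar\alpha_i$ have positive valuation. Then $\ord s\ge3/2$, so $p\mid c$. The product of all such primes is $\ll Q$. At the cost of one factor $Q^{1/4}$, we may therefore count this class with weight $p^{-1/4}$.

Suppose $k=2$, $j=1$ and $p\nmid y_0$. Here we also record the kernel of $\beta:\U/p\U\to\fa_0/p\fa_0$, a map of rank at most one. We have $P\equiv\mu y$ and $\bar P\equiv\bar\mu y\pmod p$, and all the $y_i$ are units. If $\mu\bar\mu$ is a unit, then $(\beta_1^3:\beta_2^3:\beta_3^3)\equiv(y_2y_3:y_3y_1:y_1y_2)$, which leaves at most nine kernels. Otherwise all the $\alpha_i$ or all the $\bar\alpha_i$ are nonunits, and the map is zero. We give each of these ten classes the weight $W_p=p^{1/2}$.

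With these conventions, the sum of $W=\prod_vW_v$ over all classes is $\ll w(y)Q^{1/4}$.

Fix one member $u$ of a class, together with its $c$, $\fa_0$ and $\beta$. Let $u'$ be any other member. At each place $u'=\lambda u+O(\delta W_v)$ for some scalar $\lambda$, except in the second special case. So at a prime $p$, the vector $\beta(u')$ lies in $p^{\max(j,k-j)}\beta(\U\otimes\Z_p)$. This lattice lies in $p^kW_p^{-1}\fa_0$, and it has index at least $p^{2k}|c|_p^{-1}/W_p$ in $\fa_0\otimes\Z_p$, up to bounded factors when $p\mid N$. In the second special case $\beta(u')$ lies in $p\beta(\U\otimes\Z_p)\cap p^2\fa_0$. That lattice has index at least
\[
\max(p^4,\ p^3|c|_p^{-1})\ge p^4|c|_p^{-1/2}/W_p\,.
\]
Put $W_f=\prod_pW_p$. Then $\beta(u')$ lies in a lattice with
\[
\text{minimum}\gg Bz_0^{1/2}|\Phi(y)|/W_f\,,\qquad\text{covolume}\gg B^2\Phi(y)^2c^{1/2}/W_f\,.
\]
At infinity we use (\ref{E:beta}) and undo the rescaling. With $R=Q^2Z^{-1/2}=A/(BY^2)$, we find that $\beta(u')$ lies in a centered ellipse with
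\[
\text{diameter}\ll BR\,|\Phi(y)|W_\infty\,,\qquad\text{area}\ll B^2R^2\,\Phi(y)^2W_\infty\,c/Q\,.
\]
Hence $\beta(u')$ takes $\ll W(1+Rz_0^{-1/2}+R^2Q^{-1/2})$ values. Each value comes from $O(1)$ vectors $u'$, because $u'$ has the same content as $u$ and comparable size. Summing over the classes proves the lemma.
\end{proof}

\begin{lemma}\label{L:sum}
Let $Y_1^2Y_3=Y^3$. Let $y$ run over the primitive vectors with $y_1y_3\Phi(y)\ne0$ in the box $|y_0|\le Y$, $|y_1|\le Y_1$, $|y_3|\le Y_3$, and define $w(y)$ using this $Y$. Then
\[
\sum w(y)^{25/24}\ll Y^{4+\eps}\,.
\]
If $Y_1,Y_3\ge Y^{1/2}$, then $\sum w(y)\ll Y^4$.
\end{lemma}

\begin{proof}
Let $q$ be the powerful part of $\Phi(y)$. Then
\[
w(y)^{25/24}\ll Y^\eps\left(\frac{qY^3}{|\Phi(y)|}\right)^{5/6}\frac{\gcd(\rad q,y_0)}{\rad q}\,.
\]
By the divisor bound, $y_0$ and $\Phi(y)$ determine $y$ up to $O(Y^\eps)$ choices. The first sum is therefore
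\[
\ll Y^{3+\eps}\sum_{\substack{q\ll Y^3\\ q\text{ powerful}}}q^{-1/6}\left(\frac Y{\rad q}+1\right)\ll Y^{4+\eps}\,.
\]

For the second sum put $D=Y^{1/100}$. Only $O(Y^{4+\eps}D^{-1/2})$ vectors have $q>D$ or $|\Phi(y)|<Y^3/D$, and by H\"older's inequality we may discard them. Cut the box into cubes of side $\ell=Y^{1/4}$. On each cube that remains, $Y^3/|\Phi|$ is constant up to a bounded factor. Since $|\Phi|^{-4/5}$ is locally integrable on $\Y\otimes\R$, it suffices to show that $\sum\prod_pw_p(y)\ll\ell^4$ on each cube.

Let $\kappa(p^k)$ be the integral of $w_p$ over the primitive $y\in\Y\otimes\Z_p$ with $\ord\Phi(y)=k$, and extend $\kappa$ multiplicatively. Then $\kappa(p)=1/p+O(p^{-5/4})$. For fixed $y_0$, the condition $p^k\mid\Phi(y)$ has measure $\ll k^2p^{-k}$. So $\kappa(p^k)\ll k^2p^{-1-k/5}$ for $k\ge2$.

Write $|\Phi(y)|=qp_1p_2\cdots$ with $p_1<p_2<\cdots$. Put $d=qp_1\cdots p_i$, where $i$ is maximal subject to $p_1\cdots p_i\le D$. The condition $p\mid\Phi(y)$ has density $1/p$. So for each $d$ and each $k\ge1$, the upper bound sieve shows that the $y$ for which $\Phi(y)/d$ has no prime factor up to $D^{1/(k+1)}$ satisfy
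\[
\sum_y\prod_{p\mid d}w_p(y)\ll\ell^4\,\kappa(d)\,\frac d{\varphi(d)}\,\frac{k}{\log D}\,.
\]
For these $y$ there are $O(k)$ other primes, and they contribute a factor at most $C_1^k$, for some constant $C_1$. Assign each $y$ to the least admissible $k$. The term $k=1$ is $\ll\ell^4$, since $\sum_d\kappa(d)d/\varphi(d)\ll\log D$.

If $k\ge2$, then $p_{i+1}\le D^{1/k}$. So $p_1\cdots p_i$ exceeds $D^{1/2}$ and is $D^{1/k}$-smooth. Rankin's trick with exponent $bk/\log D$ bounds the sum of $\kappa(d)d/\varphi(d)$ over these $d$ by $O_b(e^{-bk/2}\log D)$. For a large constant $b$, the sum over $k$ converges.
\end{proof}

It remains to treat the vectors $y$ that lie on the surface.

\begin{lemma}\label{L:zero}
If $Z_1,Z_3\ll1$, the number of pairs that give rise to some $y$ with $\Phi(y)=0$ is $\ll X^{1+\eps}Z_1Z_3+X^{5/6+\eps}$.
\end{lemma}

\begin{proof}
Write $u=mv$, with $m\ge1$ and $v\in\U$ primitive. By (\ref{E:third}), $y=U(v)/e$ and $t=em^3$ for a bounded integer $e$. Put $v_0=v_1v_2v_3$ and $b_i=a_iv_0^2/v_i^2$. By (\ref{E:minors}) we have $x_i/y_i-x_0/y_0=-e^2mb_i/v_0^3$. Comparing coefficients in $\Phi(x+\sigma y)=t(\sigma^2-s^2)$ now gives
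\[
b_1+b_2+b_3=e^2m^2\,,\qquad b_1b_2+b_2b_3+b_3b_1=2ex_0mv_0^2\,.
\]
So $e$, $v$, $m$ and the $a_i$ determine $x$. They then determine $s^2$, because $x_0^2-s^2y_0^2=a_1a_2a_3$. Moreover the integers $L_j=b_3+\zeta^jb_1+\zeta^{-j}b_2$ satisfy $m\mid L_1L_2$. Write $m=m_1m_2$ with $m_j\mid L_j$.

We claim that any two of $v_1,v_2,v_3,m$ have bounded greatest common divisor. Let $p\nmid N$ and $\ord v_i\ge1$. Then $\ord(sy_i)\ge3$, so (\ref{E:prim}) forces $\ord P_i=\ord\bar P_i=\ord x_i$. This integer lies in $\{0,3/2\}$, so $\alpha_i$ and $\bar\alpha_i$ are units. If also $\ord v_j\ge\ord v_i$ for some $j\ne i$, then (\ref{E:minors}) for $i$ gives $p\mid m$, and (\ref{E:minors}) for the third index $k$ gives $p\mid x_0$. Then $p$ divides both $\alpha_k$ and $\bar\alpha_k$, contrary to (\ref{E:prim}). So $b_i$ is the only unit among $b_1,b_2,b_3$, and $p\nmid m$. For $p\mid N$ the same argument applies once the valuations exceed a constant. This proves the claim.

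We have $|v_i|\ll B^{1/3}Z_i^{1/2}$. Put $N_i=B^2Z_i/|v_i|^2$, so that $1\ll N_i\ll B^2$. Let $N_-$ and $N_+$ be the smaller and the larger of $N_1,N_3$. Then $m\ll m_0=|v_0|N_+^{1/2}\ll B^2$.

Fix $e,v,m_1,m_2$, say with $m_1\le m_2$. By the claim, two solutions $(a_i)$ differ by $(v_i^2n_i)$, where $n\in\U\otimes\Q$ has bounded denominator, $\sum n_i=0$ and $n_i\ll N_i$. The numbers $l_j=n_3+\zeta^jn_1+\zeta^{-j}n_2$, for $j=1,2$, determine $n$. They satisfy $l_j\ll N_1$ and $l_1+l_2\ll N_3$, and $m_j$ divides a bounded multiple of $l_j$. So there are $\ll(N_1/m_2+1)(N_-/m_1+1)$ solutions. The sum of this over $m_1,m_2$ is
\[
\ll X^\eps\bigl(N_1N_3+N_1m_0^{1/2}+N_-m_0\bigr)\ll X^\eps\left(\frac{B^4Z_1Z_3}{|v_1v_3|^2}+\frac{B^3}{|v_1|^2}+B^3Z^{1/2}\right).
\]
Summing over the $O(BZ^{1/2})$ vectors $v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pairs}]
Take $\alpha_1$ and $\alpha_3$ to be shortest vectors, so that $Z_1\asymp z(E)$ and $Z_3\asymp z(K)$. Let $Z_1$, $Z_3$ and $Y$ run over powers of $2$; each takes $O(\log X)$ values. We may take $z_0=Z_3\gg Z$ in Lemma~\ref{L:fibre}, whose bound becomes $w(y)Q^{15/4}/Z$. Note that
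\[
Y^4Q^{15/4}/Z=XZQ^{-1/4}\,.
\]
Fix a small $\eta>0$. By Lemmas~\ref{L:sum} and~\ref{L:zero}, the ranges with $\min(Z_1,Z_3)\le X^{-\eta}$ contribute $O(X^{1-\eta/2})$. We may therefore assume that $Z_1,Z_3>X^{-\eta}$.

Suppose $\Phi(y)\ne0$. The terms with $Q>X^\eta$ contribute $O(X^{1-\eta/5})$. For the others the second bound of Lemma~\ref{L:sum} applies, and they contribute $O(XZ)$. The sum of $Z=Z_1^2Z_3$ over the ranges with $\min(Z_1,Z_3)\ll\eps$ is $O(\eps)$.

Suppose $\Phi(y)=0$. The number $(\alpha_1^3-\bar\alpha_1^3)/2r=cv_1^3/e$ is $O(B)$, so it lies in a fixed subset of $\Z[\zeta]$ of size $\ll\sum_{c\ll B}(B/c)^{2/3}\ll B$. As a function of $\alpha_3$, the quantity $\Phi(cy)$ is a binary cubic form. It is nonzero, since $(\alpha_3^3-\bar\alpha_3^3)/r$ is not proportional to a cube. We may therefore keep $\alpha_1$ and replace $\alpha_3$ by a primitive vector of the size of the second minimum, in such a way that the new $y$ has $\Phi(y)\ne0$.

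The new values of $Z_3^{\pm1}$ are $X^{O(\eta)}$. Apply Lemmas~\ref{L:fibre} and~\ref{L:sum} again. The terms with $Q>X^{1/1000}$ contribute $X^{1-1/4000+O(\eta)}$. For the others the new $c$ is $\ll X^{1/1000}$, so $y$ lies in a set of size $B^3X^{1/1000+O(\eta)}$. By H\"older's inequality, these contribute $X^{1-1/200+O(\eta)}$. Both bounds are acceptable if $\eta$ is small.
\end{proof}

Taking $N=6$ and using Scholz's theorem, we obtain, as $d$ runs over fundamental discriminants,
\begin{equation}\label{E:square}
\sum_{|d|\le X}h_3(d)h_3(-3d)\ll X\,.
\end{equation}

\section{Isotropic planes}\label{planes}

Let $\CC\subset\wedge^2V$ be the cone of nonzero vectors $\xi=A\wedge B$ whose plane $\Pi=\langle A,B\rangle$ is totally isotropic. It has dimension $10$. The commutator $C=[A,B]$ depends only on $\xi$. Let $\chi=x^3+\chi_2x+\chi_3$ be its characteristic polynomial, and let $\CC^\circ$ be the open set where $\disc\chi\ne0$.

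\begin{lemma}\label{L:orbits}
Let $k$ have characteristic $0$, let $\chi\in k[x]$ be separable, and put $K=k[x]/(\chi)$. The $H(k)$-orbits in $\CC(k)$ with polynomial $\chi$ correspond to the elements of $T^1(k)/\pi T(k)$, and the stabilizer is $S$. The form $\det(xA+yB)$ has discriminant $-\disc\chi/27$, and its roots form the $S$-torsor attached to the orbit.
\end{lemma}

\begin{proof}
The cube of every element of $\Pi$ is scalar, so $A^2B+ABA+BA^2$ is scalar too. It follows that $\tr A^3B^2=\tr A^2BAB=0$. Hence $\tr A=\tr AC=\tr AC^2=0$, and likewise for $B$.

Over $\bar k$ take $C=\diag(C_1,C_2,C_3)$. Then $A$ and $B$ have zero diagonal. Because $[A,B]$ is diagonal, the entries of $A$ and $B$ in the positions $(i,i+1)$ are proportional, with indices modulo $3$. The same holds in the positions $(i+1,i)$. So $\xi=A_+\wedge A_-$, with $A_\pm$ supported on these two sets of positions. Isotropy and $[A_+,A_-]=C$ are together equivalent to
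\begin{equation}\label{E:diag}
A_+A_-=\tfrac13\diag(C_1-C_2,\ C_2-C_3,\ C_3-C_1)\,.
\end{equation}
This gives the discriminant, since $\det(xA_++yA_-)=x^3\det A_++y^3\det A_-$.

By (\ref{E:diag}), $\xi$ is determined by $C$ and the line through $A_+$, whose three entries are arbitrary nonzero numbers. The centralizer $T$ of $C$ permutes these lines transitively. The stabilizer is $S$, generated by $D=\diag(1,\zeta,\zeta^2)$. If $\sigma$ is a cyclic permutation matrix, the plane spanned by $\chi'(C)\sigma$ and $\chi'(C)\sigma^{-1}$ is Galois stable and supplies a rational solution. The solutions therefore form a trivial torsor under $T/S=T^1$. Since $C$ is unique up to $H(k)$-conjugacy, the description of the orbits follows.

Finally, $S$ permutes the three roots of $\det|_\Pi$ simply transitively, and at the base point the root $\chi'(C)(\sigma-\sigma^{-1})$ is rational.
\end{proof}

The derivation of (\ref{E:diag}) is valid in every characteristic other than $2$ and $3$. It shows that $A$ and $B$ generate the full matrix algebra whenever $\disc\chi\ne0$.

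We need two further planes,
\[
\Pi_1=\langle DA_+,\,D^{-1}A_-\rangle\,,\qquad\Pi_2=\langle D^{-1}A_+,\,DA_-\rangle\,.
\]
They do not depend on the ordering of the $C_i$. So they are defined over $k(\zeta)$, and $\zeta\mapsto\zeta^{-1}$ interchanges them. Let $x\circ y$ denote the traceless part of $xy-\zeta yx$. Write $C=c_+D+c_-D^{-1}$, so that $\tr C^2=6c_+c_-$. The relations $A_\pm D=\zeta^{\pm1}DA_\pm$ give
\begin{equation}\label{E:circ}
C\circ A_\pm=(1-\zeta^2)\,c_\pm D^{\pm1}A_\pm\,.
\end{equation}

\begin{lemma}\label{L:three}
We have $\Pi\circ\Pi_1=0$, and $\circ$ induces an isomorphism $\Pi^\perp/\Pi\to\Hom(\Pi_1,\Pi_2)$ over $k(\zeta)$. If $k=\Q$, $K$ is generic, and $\det|_\Pi$ defines a field $K'$, then $\det|_{\Pi_1}$ defines $E(K,K')$.
\end{lemma}

\begin{proof}
Write $A_+A_-=\mu D+\mu'D^{-1}$, so that $A_-A_+=\zeta^{-1}\mu D+\zeta\mu'D^{-1}$. Multiplying out gives $\Pi\circ\Pi_1=0$. With $D'=\mu D-\mu'D^{-1}$, a basis of $\Pi^\perp/\Pi$ is $D$, $D^{-1}$, $D'A_+$, $A_-D'$. Each of these kills one basis vector of $\Pi_1$. On the other they act, up to nonzero scalars, by
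\[
DA_+\mapsto D^{-1}A_+\,,\quad D^{-1}A_-\mapsto DA_-\,,\quad DA_+\mapsto DA_-\,,\quad D^{-1}A_-\mapsto D^{-1}A_+
\]
respectively. For instance, $(D'A_+)\circ(DA_+)=(\zeta^2-1)\det(A_+)DA_-$.

For the last statement, rescale $A_\pm$ so that they are conjugate over $\Q(\sqrt\Delta)$. We may take $\tau^3=(c_+/c_-)^3$ and $\tau'^3=\det A_+/\det A_-$. The matrices $c_\pm D^{\pm1}A_\pm$ form a basis of $\Pi_1$ and are conjugate under $\mathrm{Gal}(L/\Q(\zeta))$. The ratio of their determinants is $(\tau\tau')^3$.
\end{proof}

We turn to integral orbits. Let $p\ge5$ and let $a$ be a positive integer. Put $I=\Z_p^3$ and $J=\diag(a^{-1},1,1)I$. A traceless element of $\Hom(I,J)$ has the block form
\[
A=\begin{pmatrix}-\tr A_0&\rho_A/a\\ \gamma_A&A_0\end{pmatrix},
\]
where the row $\rho_A$, the column $\gamma_A$ and the $2\times2$ matrix $A_0$ are integral. For a column $\gamma$ let $\gamma^\flat=(\gamma_2,-\gamma_1)$. Then
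\begin{equation}\label{E:flat}
\gamma\gamma'^\flat-\gamma'\gamma^\flat=(\gamma'^\flat\gamma)\cdot1\,.
\end{equation}
Note also that if $\gamma$ is primitive and $\gamma\rho$ is scalar modulo $a$, then $\rho\equiv0\pmod a$.

For $\lambda\in(\Z_p/a)^\times$, let $\Lambda(\lambda)$ be the lattice of those $A$ with $\rho_A\equiv\lambda\gamma_A^\flat\pmod a$. Then $\Lambda(1)=\upsilon(1/a)\,\mathfrak{sl}_3(\Z_p)$, where $\upsilon(b)$ is the unipotent isometry of $V$ that adds $b\gamma_A^\flat$ to the upper right block. We regard $\upsilon(b)$ as an element of $G$.

A \emph{frame} is an $H(\Q_p)$-translate of $(I,J,\Lambda(1))$, where the pair $(I,J)$ is taken up to scaling. Consider the stabilizer of $(I,J)$. Its block unipotent elements fix $\gamma_A$ and $\rho_A$ modulo $a$, and a block diagonal element $\diag(h_1,h_2)$ multiplies $\lambda$ by $h_1^2/\det h_2$. So a frame consists of lattices $I\subset J$ with $J/I\cong\Z_p/a$, together with a choice of $\lambda$. The stabilizer $\Gamma_p$ of the standard frame is $H(\Z_p)$ if $p\nmid a$. If $p\mid a$, it has index $|a|_p^{-3}(1-p^{-3})$ in $H(\Z_p)$.

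For $\xi\in\CC^\circ(\Q_p)$, let $n_p(\xi)$ be the number of frames $(I,J,\Lambda)$ for which $\xi$ is a primitive vector of $\wedge^2\Lambda$. We say that a binary cubic form $g$ has \emph{invariants} $(a,\chi)$ if $g(s,t)=a\det(s+t\delta)$, where $\delta-C$ is scalar. Its discriminant is then $\Delta=a^4\disc\chi$. The form $f(x,y)=a\det(xA+yB)$ has discriminant $-\Delta/27$.

\begin{lemma}\label{L:good}
\begin{itemize}
\item[(a)] If $n_p(\xi)>0$, then some form over $\Z_p$ has invariants $(a,\chi)$.
\item[(b)] Suppose that such a form exists and that $\ord\Delta\le1$. Then $n_p(\xi)=1$ if the class of $\xi$ lies in $U_p$, and $n_p(\xi)=0$ otherwise.
\item[(c)] For the frame in (b), put $\Lambda_j=\Pi_j\cap(\Hom(I,J)\otimes\Z[\zeta])$. Then $a\det$ is an integral form on $\Lambda_1$ with $\ord\disc\le1$, and $(\Lambda\cap\Pi^\perp)\circ\Lambda_1\subset\Lambda_2$.
\end{itemize}
\end{lemma}

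\begin{proof}
Let $A,B$ be traceless elements of $\Hom(I,J)$. The lower left block of $[A,B]$ is integral, and its top row has denominator $a$. Its lower right block is $(\gamma_A\rho_B-\gamma_B\rho_A)/a$ plus an integral matrix. So some $\delta=C+\text{scalar}$ lies in $\Hom(I,J)$ if and only if
\begin{equation}\label{E:scalar}
\gamma_A\rho_B-\gamma_B\rho_A\ \text{ is scalar modulo $a$.}
\end{equation}
By (\ref{E:flat}) this holds for $A,B\in\Lambda(\lambda)$. Then both $g$ and $f$ are integral, which proves (a).

Now let $\ord\Delta\le1$. A basis of $\Pi$ with $A\wedge B=\xi$ and $f$ integral exists exactly when the algebra of $f$ is not totally ramified. By Lemmas~\ref{L:Selmer} and~\ref{L:orbits}, this means that the class lies in $U_p$. Assume that it does. The forms $f$ and $g$ are maximal, so the lattice $\Z_pA+\Z_pB$ is unique, and $\delta$ is unique modulo $\Z_p$. We may suppose that $f(1,0)$ is a unit.

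Choose $(s,t)$ at which $g$ and its Hessian are units, and choose $s',t'\in\Z_p$ with $st'-ts'=1$. Put
\[
n=s+t\delta\,,\qquad\delta'=n^{-1}(s'+t'\delta)\,,\qquad A'=n^{-1}A\,,\qquad B'=n^{-1}B\,.
\]
The eigenvalues satisfy $\delta'_i-\delta'_j=(\delta_i-\delta_j)/(n_in_j)$. So by (\ref{E:diag}), the matrices $A',B'$ span an isotropic plane, and $C'=[A',B']$ is the traceless part of $\delta'$. Also $\det(xA'+yB')=f/g(s,t)$, the ring $\Z_p[\delta']$ is the maximal order, and $\tr C'^2$ is a unit.

We claim that $A'$ and $B'$ preserve a lattice. Over $\bar\Q_p$, after conjugating and making an integral change of basis, we may take $A'=D$ and $B'=(b_{ij})$ with zero diagonal. The integral quantities $\tr B'^2$, $\tr DB'^2$ and $\tr C'^2$ are, up to units, the three Fourier coefficients of the sequence $b_{i,i+1}b_{i+1,i}$. Likewise $\det B'$ and $\det C'$ are, up to units, $b_{12}b_{23}b_{31}\pm b_{13}b_{32}b_{21}$. Thus the product of the $b_{ij}$ around every cycle is integral. The words in $A',B'$ are therefore bounded, and the claim follows.

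Let $I$ be such a lattice. The characteristic polynomial $z^3-f(x,y)/g(s,t)$ has no linear factor modulo $p$, since $p^2\nmid\Delta$. So $I/pI$ is irreducible, and $I$ is unique up to scaling. Put $J=nI$. Since $n^{-1}=t'-t\delta'$ and $n^{-1}\delta=s\delta'-s'$, each of $1,\delta,A,B$ maps $I$ into $J$. Also $J/I\cong\Z_p[\delta']/(t'-t\delta')\cong\Z_p/a$.

If $p\mid a$, then $\gamma_A$ and $\rho_A$ are primitive, because $f(1,0)$ is a unit. Moreover $\rho_A\gamma_A\equiv0\pmod a$, because $\tr A^2=0$. Hence $\rho_A\equiv\lambda\gamma_A^\flat$ for a unique unit $\lambda$. By (\ref{E:flat}) and (\ref{E:scalar}), the matrix $\gamma_A(\rho_B-\lambda\gamma_B^\flat)$ is scalar modulo $a$. So $B\in\Lambda(\lambda)$ as well. The vector $\xi$ is primitive, since $\ord\disc f\le1$.

Conversely, any frame counted by $n_p(\xi)$ has $nI\subset J$, and comparing determinants gives equality. So $A'$ and $B'$ preserve $I$, and the frame is the one just constructed. This proves (b).

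The vectors $n(C'\circ A')$ and $n(C'\circ B')$ lie in $\Lambda_1$. By (\ref{E:circ}), the discriminant of $a\det$ on their span is $\Delta(\tr C'^2)^6$ times a unit. This gives the first part of (c).

The second part is clear if $p\nmid a$. Otherwise let $x\in\Lambda_1$. From $A\circ x=0$ we see that $\gamma_A\rho_x-\zeta\gamma_x\rho_A$ is scalar modulo $a$. Hence $\rho_x\equiv\zeta\lambda\gamma_x^\flat$. For $w\in\Lambda$ put $\kappa=\zeta\lambda\gamma_x^\flat\gamma_w$. Up to integral terms, the matrix $wx-\zeta xw$ has lower right block $(\kappa/a)\cdot1$ and trace $3\kappa/a$. So $w\circ x$ lies in $\Hom(I,J)\otimes\Z[\zeta]$, and Lemma~\ref{L:three} completes the proof.
\end{proof}

At the other primes a rough bound is enough.

\begin{lemma}\label{L:bad}
If $\ord a\le1$ and $k=\lfloor(\ord\Delta)/2\rfloor\ge1$, then
\[
p^{\lfloor k/3\rfloor-2k}\,n_p(\xi)\ll k^{O(1)}p^{-1-k/12}\,.
\]
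\end{lemma}

\begin{proof}
We suppress factors $k^{O(1)}$. A frame determines the lattice $\Lambda\cap\Pi$. Let $p^e$ be the content of $f$ on it, so that $2e\le k$. By (F2) there are $\ll p^{\lfloor(k-2e)/3\rfloor}$ such lattices. Fix one, with a basis $A,B$ such that $\ord f(1,0)=e$. We count the frames whose lattice $\Lambda$ contains $A$ and $B$.

The matrices $aA$ and $aB$ preserve $I$. By the remark after Lemma~\ref{L:orbits} and the Nullstellensatz over $\Z[1/6]$, they generate a ring containing $p^{O(k)}\mathrm{End}(I)$. So any two of the possible lattices $I$ agree, after scaling, up to index $p^{O(k)}$.

Since $A^2$ is the adjugate of $A$, the lattice $I$ is a module over the order $R=\Z_p+\Z_paA+\Z_paA^2$, which has discriminant $-27a^2f(1,0)^2$. Let $\OO$ be the maximal order of $\Q_p[A]$. Up to scaling, there are $O(k^2)$ possibilities for $\OO I$.

An order of index $p^i$ in $\OO$ has $\ll p^{3i/2}$ modules $I$ with $\OO I=\OO$. Indeed, such a module contains a unit of $\OO$, so it is a unit times a group lying between the order and $\OO$. There are $\ll p^i$ classes of units. There are $\ll p^{i/2}$ intermediate groups, since the quotient has rank at most two.

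If $p\nmid a$, or if $AI\not\subset I$, then $J=I+AI$ and $A$ determines $\lambda$. As $[\OO:R]\le p^{e+1}$, this gives $\ll p^{3(e+1)/2}$ frames. If $p\mid a$ and $AI\subset I$, then $e\ge1$, the order $\Z_p[A]$ has index at most $p^{e-1}$, and there are $O(p^3)$ choices of $(J,\lambda)$. This gives the same bound. For $k\ge3$ the lemma follows from
\[
\frac k3-2k+\frac{k-2e}3+\frac{3(e+1)}2\le\frac32-\frac{11k}{12}\le-1-\frac k{12}\,.
\]

For $k\le2$ it suffices to bound the number of frames by $O(p^{2e})$. If $e=0$, or if $e=1$ and $p\nmid a$, then $R=\OO$ and there are $O(1)$ frames. If $e=1$ and $p\mid a$, then $\OO=\Z_p[A]$ and $R=\Z_p+p\OO$, so there are $O(p^2)$ lattices $I$. Only $O(1)$ of them satisfy $AI\subset I$. For these, $pJ/pI$ is one of at most three eigenlines of $A$, and there are fewer than $p$ choices of $\lambda$.
\end{proof}

\section{The average size of the $3$-torsion}\label{ave}

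Fix a sign, a multiple $N$ of $6$, and a cubic \'etale algebra over $\Q_p$ for each $p\mid N$. Let $\FF_0$ be the set of generic cubic fields with this sign and these completions, and with no other totally ramified prime. The numbers $g_K$, $t_K$ and $m=m_K$ are constant on $\FF_0$.

\begin{proposition}\label{P:main}
The average of $|\Sigma_K|$ over $\FF_0$ is $1+3m$.
\end{proposition}

\begin{proof}
A nontrivial element of $\Sigma_K$ gives a cubic field $K'$ such that $(K,K')$ is a pair. Each pair arises at most twice. So Proposition~\ref{P:pairs} applies to these elements. We proceed in five steps.

\medskip\noindent\emph{Step 1: weights.}
Fix large parameters $M\ge N$ and $Z$. The forms equivalent to the form $g$ of $K$ that have $a=g(1,0)>0$, taken modulo the translations $g(s+bt,t)$, correspond to the primitive vectors of $\Z^2$. Since $g$ is maximal and $K$ is not cyclic, they have distinct invariants $(a,\chi)$.

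For $p\le M$, let $d_p(K)$ be the proportion of primitive $\alpha\in\Z_p^2$ with $\ord g(\alpha)\le1$. It is positive, it depends only on $K\otimes\Q_p$, and it equals $1+O(p^{-2})$. Put $w_p(a,\chi)=1/d_p$ if $\ord a\le1$ and $(a,\chi)$ are the invariants of a maximal form over $\Z_p$ whose algebra is allowed in $\FF_0$. Put $w_p(a,\chi)=0$ otherwise. This function depends on $a$ only through $\ord a$.

Fix a nonzero continuous function $w^0\ge0$ of real $\chi$, even in $\chi_3$, with compact support in the region where $\disc\chi$ has the given sign. Put
\[
w_\infty(\chi)=Z^{-1}w^0(Z^2\chi_2,Z^3\chi_3)\,,\qquad w(K)=\sum_{(a,\chi)}w_\infty(\chi)\prod_{p\le M}w_p(a,\chi)\,,
\]
where the sum runs over the invariants just described.

Real forms of a given sign are equivalent up to scalars. So $Z\,w(K)$ is the sum of a fixed function in $C_c(\R^2)$, dilated by $\sqrt Z$, over the primitive vectors of a lattice of covolume one, with bounded periodic weights of mean one. The lattice has minimum comparable to $z(K)^{1/2}$. It follows that $w(K)\ll1$, uniformly in $M$ and $Z$. The same bound holds for the analogous sum attached to any class of integral forms. After normalizing $w^0$, we also have $w(K)\to1$ as $Z\to\infty$, uniformly for $z(K)\ge\eps$.

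Let $\psi\ge0$ lie in $C_c((0,\infty))$, and define
\[
N_0=\sum_{K\in\FF_0}\psi(|\Delta|/X)\,w(K)\,,\qquad N_1=\sum_{K\in\FF_0}\psi(|\Delta|/X)\,w(K)\,(|\Sigma_K|-1)\,.
\]
We shall prove that, as $X\to\infty$,
\begin{equation}\label{E:goal}
N_1=3mN_0+O(\eps_MX)+o(X)\,,
\end{equation}
where $\eps_M\to0$ as $M\to\infty$, and the $O$-term is independent of $Z$.

This suffices. The fields with $z(K)<\eps$ contribute an arbitrarily small multiple of $X$ to either sum, with or without the weight $w(K)$; for $N_1$ this is Proposition~\ref{P:pairs}. Letting $Z\to\infty$, then $\eps\to0$, and then $M\to\infty$, we may remove $w(K)$ and the $O$-term from (\ref{E:goal}). Finally we let $\psi$ approximate the indicator function of $(0,1]$, using Proposition~\ref{P:pairs} near $0$.

\medskip\noindent\emph{Step 2: the sum $N_0$.}
Put $\psi_a(\chi)=\psi(a^4|\disc\chi|/X)$ and $d\chi=d\chi_2\,d\chi_3$. Let $\VV=\sum_a\VV_a$, where
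\[
\VV_a=\int_{\R^2}\psi_aw_\infty\,d\chi\ \prod_{p\le M}\int_{\Q_p^2}w_p(a,\chi)\,d\chi\ \prod_{p>M}|a|_p^{-3}\,.
\]
Only $a\asymp X^{1/4}$ contribute. Count the integral forms $(a,b,c,d)$ with $0\le b<3a$, using the weight $\psi_aw_\infty\prod w_p$. The map $(c,d)\mapsto(\chi_2,\chi_3)$ has Jacobian $\pm a^{-2}$, and a maximal form over $\Z_p$ is determined up to translation by its invariants. So the count is $\VV+o(X)$. Reducible forms and non-generic fields contribute $o(X)$. By (F1), the forms with $p^2\mid\Delta$ for some $p>M$ contribute $O(X/M)$. Therefore
\begin{equation}\label{E:N0}
N_0=\VV+O(X/M)+o(X)\,.
\end{equation}
In particular $\limsup\VV/X$ is bounded independently of $M$ and $Z$.

\medskip\noindent\emph{Step 3: periods.}
The cone $\CC$ is the minimal nilpotent orbit of $G$. It carries an invariant top form $d\xi$, which is homogeneous of degree $5$. On $\CC^\circ$, the ratio of $d\xi$ to $dh\,d\chi$ is an invertible regular function of $\chi$, and hence a constant times a power of $\disc\chi$. As $d\chi$ also has degree $5$, the ratio is constant. We normalize it to be $1$.

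For a function $\phi_v$ on $\CC^\circ(\Q_v)$, write $O_v(\xi)=\int_{H(\Q_v)}\phi_v(h^{-1}\xi)\,dh$. Then
\begin{equation}\label{E:jac}
\int\phi_v\,d\xi=\int\sum_\xi\frac{O_v(\xi)}{|S(\Q_v)|}\,d\chi\,,
\end{equation}
where the sum runs over the orbits with polynomial $\chi$. Using local sections and partitions of unity, choose $\phi_v\ge0$ in $C_c(\CC^\circ(\Q_v))$, for $v=\infty$ and $v\le M$, such that
\[
O_\infty=\psi_aw_\infty\,,\qquad O_p=w_p(a,\chi)\mathbf 1_{U_p}\,.
\]
We take $\phi_\infty$ to be $\psi_a$ times a fixed function, and we let $\phi_p$ depend on $a$ only through $\ord a$. For $p>M$, let $\phi_p$ be the indicator function of the primitive vectors of $\wedge^2\mathfrak{sl}_3(\Z_p)$. Its integral over $\CC(\Q_p)$ is $1+O(p^{-2})$. Put
\[
\phi^{(a)}=\prod_v\phi_v\,,\qquad F_a(g)=\sum_{\xi\in\CC(\Q)}\phi^{(a)}(g^{-1}\xi)\,,\qquad c_a=\prod_{p>M}\vol(\Gamma_p)^{-1}\,.
\]
The functions $F_a$ are continuous on $[G]$. As $a$ and $X$ vary, their restrictions to any compact set form a precompact family.

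The stabilizer in $G$ of a point of $\CC$ is a semidirect product of a unipotent group with $\mathrm{SL}_2\times\mathrm{Res}_{\Q(\zeta)/\Q}\mathrm{SL}_2$. It has trivial $H^1$ and Tamagawa number $1$. Unfolding therefore gives the mean value formula $\int_{[G]}F_a=\int_{\CC(\A)}\phi^{(a)}$. By (\ref{E:jac}) and the formula for the index of $\Gamma_p$,
\begin{equation}\label{E:mean}
c_a\int_{[G]}F_a=m\VV_a\,(1+O(1/M))\,.
\end{equation}

Let $\upsilon_a\in G(\A)$ equal $\upsilon(1/a)$ at the primes $p>M$, and $1$ at the other places. Unfolding over $H$ gives
\begin{equation}\label{E:unfold}
c_a\int_{[H]}F_a(h\upsilon_a)\,dh=\sum_{\xi\in H(\Q)\backslash\CC^\circ(\Q)}\frac{O_\infty(\xi)}{|S(\Q)|}\prod_{p\le M}O_p(\xi)\prod_{p>M}n_p(\xi)\,.
\end{equation}
By Lemmas~\ref{L:orbits} and~\ref{L:good}, $N_1$ is exactly the sum over $a$ of those terms for which $(a,\chi)$ comes from the maximal order of a field in $\FF_0$ and the class of $\xi$ is nontrivial.

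The cubic form $\det\circ\,\upsilon(1/a)$ has denominator $a$. Since $\ord_pa\le1$ for $p\le M$, Theorem~\ref{T:GO} applies to $\upsilon_a$. So for every $\Psi\in C_c([G])$, uniformly in $a$,
\begin{equation}\label{E:equi}
\int_{[H]}(\Psi F_a)(h\upsilon_a)\,dh=3\int_{[G]}\Psi F_a+o(1)\,.
\end{equation}
Note that $\sum_ac_a\ll X$ for fixed $M$ and $Z$.

\medskip\noindent\emph{Step 4: the upper bound.}
Let $\xi$ contribute to $N_1$, and suppose that $z(K')$ and $z(E)$ are at least $\eps$. We claim that, whenever $\phi^{(a)}((h\upsilon_a)^{-1}\xi)\ne0$, the point $h\upsilon_a$ lies in a compact subset of $[G]$ depending only on $M$, $Z$ and $\eps$.

Let $\LL\subset V(\Q)$ be the lattice with completions $(h\upsilon_a)_p\,\mathfrak{sl}_3(\Z_p)$, and give it the norm $\|h_\infty^{-1}\cdot\|$. By Mahler's criterion we must show that its nonzero vectors have length $\gg1$. For $v=\infty$ and $v\le M$, the vector $h_v^{-1}\xi$ lies in a fixed compact subset of $\CC^\circ(\Q_v)$. So on $\Pi$, $\Pi_1$ and $\Pi_2$, our norm is comparable to the norm $\|\cdot\|_{\det}$ of Section~2.

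The lattice $\LL\cap\Pi$ has covolume $\asymp1$, and on it $a\det$ is a nearly maximal form for $K'$. Since $z(K')\ge\eps$, both of its successive minima are $\asymp1$. The trace pairing is integral on $\LL$. Pairing with a reduced basis of $\LL\cap\Pi$ therefore shows that the vectors outside $\Pi^\perp$ have length $\gg1$.

It remains to consider $w\in\LL\cap\Pi^\perp$ with $w\notin\Pi$. Let $\LL_j\subset\Pi_j$ be the $\Z[\zeta]$-lattice that equals $\Lambda_j$ at each $p>M$, and equals $\Pi_j\cap(\LL\otimes\Z[\zeta])$ at each $p\le M$. By Lemmas~\ref{L:three} and~\ref{L:good}(c), $a\det$ is a nearly maximal form for $E$ on $\LL_1$. Since $z(E)\ge\eps$, the two successive minima of $\LL_1$ are comparable. The lattice $\LL_2$ is the complex conjugate of $\LL_1$, so it has the same minima. By the same two lemmas, $x\mapsto3w\circ x$ is a nonzero map from $\LL_1$ to $\LL_2$. Its operator norm is $\ll\|w\|$, and so $\|w\|\gg1$. This proves the claim.

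Choose $0\le\Psi\le1$ equal to $1$ on this compact set. By Proposition~\ref{P:pairs}, the remaining $\xi$ contribute $O(\eps X)+o(X)$. Combining (\ref{E:mean}), (\ref{E:unfold}) and (\ref{E:equi}), and letting $\eps\to0$, we obtain
\[
N_1\le3m\VV+O(X/M)+o(X)\,.
\]

\medskip\noindent\emph{Step 5: the lower bound.}
We keep only those $a$ that are not divisible by $p^2$ for any $p>M$. We also multiply $\phi^{(a)}$ by the indicator function of two $H$-invariant conditions, which concern the primes $p\equiv1\pmod3$ with $N<p\le M$. The first is that $\disc\chi$ is a nonsquare at some such prime. The second is that, at some such prime, $\chi$ is irreducible and the class of $\xi$ is nontrivial.

After summation over $a$, the main term (\ref{E:mean}) factors asymptotically into local integrals over $(a,\xi)$. At each of these primes both events have probability bounded below; for the second, note that $|U_p|=3$ when $p$ is inert. So our restrictions remove a proportion of the main term that tends to $0$ as $M\to\infty$, independently of $Z$.

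Use $F_a\ge\Psi F_a$ in (\ref{E:equi}), and let $\Psi$ increase to $1$. We find that the sum over $a$ of the restricted version of (\ref{E:unfold}) is at least $3m\VV-O(\eps_MX)-o(X)$.

In every term of this sum, $\chi$ defines a generic field $K$ and the class of $\xi$ is nontrivial. By Lemma~\ref{L:good}(a), $(a,\chi)$ are the invariants of an integral form, that is, of an order in $K$. If its discriminant $\Delta$ is not divisible by $p^2$ for any $p>M$, the term belongs to $N_1$.

For the other terms put $n=\prod_{p>M}p^{\lfloor(\ord_p\Delta)/2\rfloor}$, so that $n>1$. The resolvent of $K$ has discriminant $d$ with $|d|\ll X/n^2$. Outside $Nn$, the field $K$ is not totally ramified and the class of $\xi$ is unramified. So by (F3) there are $\ll81^{\omega(n)}h_3(d)h_3(-3d)$ choices for the field and the class. The orders are counted by (F2), and each order has total weight $O(1)$. By (\ref{E:square}) and Lemma~\ref{L:bad}, these terms contribute
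\[
\ll X\sum_{n>1}\ \prod_{p^k\|n}(k+1)^{O(1)}p^{-1-k/12}\ll XM^{-1/12}\,,
\]
where $n$ has only prime factors greater than $M$.

Thus $N_1\ge3m\VV-O(\eps_MX)-o(X)$, after enlarging $\eps_M$. Together with Step~4 and (\ref{E:N0}), this proves (\ref{E:goal}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
By Proposition~\ref{P:main} and Lemma~\ref{L:Selmer}, the average of $|\Cl_K[3]|$ over $\FF_0$ is
\[
3^{t_K-u_K}(1+3m_K)=3^{t_K-u_K}+g_K\,.
\]
Let $N$ be the product of the primes up to $Y$, where $Y$ is large. The generic fields of $\FF$ with no totally ramified prime greater than $Y$ form a finite union of families $\FF_0$. So the theorem holds for them.

Consider the cubic fields with a given resolvent $\Q(\sqrt d)$ and a given product $n$ of totally ramified primes. Each has $|\Delta|\ge|d|n^2$. By (F3) and Lemma~\ref{L:Selmer}, together they contribute $\ll n^{\eps}h_3(d)h_3(-3d)$ to either side of the theorem. The non-generic fields have $d=1$ or $d=-3$, so they contribute $O(X^{1/2+\eps})$. By (\ref{E:square}), the fields with $n>Y$ contribute $O(XY^{-1+\eps})$. Now let $Y\to\infty$.
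\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
The average of $g_K$ is $\overline g$, by~\cite[Theorem 2]{MT}. By (F1) and the tail estimate in the previous proof, the average of $3^{t_K}$ is $\prod_p(1+2/(p^2+p+1))$. This product is approximately $1.732$. Now apply Theorem~\ref{T:2}.
\end{proof}

\section{Cubic fields with class number prime to $3$}\label{NE}

\begin{proof}[Proof of Corollary~\ref{C:1}]
Among the fields with $g_K=1$ and $t_K=t$, the average of $|\Cl_K[3]|-1$ is $3^{t-u_K}$. This quantity is at least $2$ whenever the class number is divisible by $3$. So a proportion at least $1-3^{t-u_K}/2$ of these fields have class number prime to $3$.

By the local densities in~\cite{MT}, the fields with $g_K=1$ and $t_K=t$ have density equal to the coefficient of $x^t$ in
\[
\prod_p\left(1-\frac1{p^2+p+1}\right)\cdot\left(1+\frac{2x}{27}\right)\prod_{p\equiv2\ (\mathrm{mod}\ 3)}\left(1+\frac x{p(p+1)}\right).
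\]
For $t=0,1,2$ these coefficients exceed $0.730$, $0.212$ and $0.018$. The lower densities are therefore at least
\[
\tfrac{17}{18}(0.730)+\tfrac56(0.212)+\tfrac12(0.018)>0.87\qquad\text{and}\qquad\tfrac56(0.730)+\tfrac12(0.212)>0.71
\]
in the totally real and complex cases respectively. At least $75\%$ of totally real cubic fields have odd class number~\cite{Bh}, and the last statement follows.
\end{proof}

The work of McGown and Tucker was prompted by the question of how many totally real cubic fields are norm-Euclidean. That question remains open. Corollary~\ref{C:1} shows that the $3$-part of the class group, of which the genus number is one piece, rules out at most $13\%$ of these fields. The $2$-part and the $3$-part together rule out at most $38\%$.

\end{document}
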